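\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\CC}{\mathcal C}\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}\newcommand{\bS}{\mathbb S}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}
\newcommand{\bD}{\mathbb D}\newcommand{\bE}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Rat}{Rat}\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Leb}{Leb}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\area}{area}

\begin{document}
\title[Response of Collet--Eckmann rational maps]
{On the response of the physical measure of Collet--Eckmann rational maps}
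\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational maps of degree $d\ge2$ which satisfy the Collet--Eckmann
condition at every critical point form a set of positive Lebesgue measure.
Each has an absolutely continuous invariant probability measure $\mu_f$.
We show that, up to a null set, these maps form a countable union of compact
sets on which the density of $\mu_f$ has modulus of continuity $h|\log h|^2$
in $L^1$. For a Lipschitz observable $\phi$, we prove that the increments of
$\RR_\phi(f)=\int\phi\,d\mu_f$, divided by $h\sqrt{|\log h|}$, satisfy a
central limit theorem with an explicit variance. In particular, if $\phi$ is
real analytic and not constant, then $\RR_\phi$ is H\"older in the sense of
Whitney for every exponent below one, but is not Lipschitz on any set of
positive measure. Linear response in the sense of Whitney therefore fails at
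almost every such map.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Linear response in the presence of critical points}

Let $\mu_f$ be the physical measure of a dynamical system $f$, and let $\phi$
be an observable. One says that \emph{linear response} holds if
$\RR_\phi(f)=\int\phi\,d\mu_f$ is a differentiable function of $f$. This is the
case for smooth hyperbolic attractors \cite{Ru1}. When $f$ has critical points,
the chaotic parameters may form a set of positive measure without interior.
Ruelle asked whether differentiability survives in the sense of Whitney, that
is, after restriction to a large set of parameters. We refer to \cite{Ru2} and
to the survey \cite{Ba} for this problem.

Most of what is known concerns interval maps. For piecewise expanding maps,
Keller \cite{Ke} obtained the modulus of continuity $h|\log h|$, and Baladi and
Smania \cite{BS} proved linear response for perturbations tangent to the
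topological class. For transversal families, de Lima and Smania \cite{dLS}
found a central limit theorem for the increments of $\RR_\phi$, which rules out
Lipschitz continuity on sets of positive measure. A law of the iterated
logarithm appeared very recently \cite{LIL}. For smooth unimodal maps, Baladi,
Benedicks, and Schnellmann \cite{BBS} proved a Whitney--H\"older bound with
exponent $1/2$, up to logarithms, together with a lower bound along sequences
converging to Misiurewicz--Thurston parameters.

The other classical family with an abundance of chaotic parameters is the space
$\Rat_d$ of rational maps of the Riemann sphere. Rees \cite{Re} showed that a
set of positive measure of these maps preserve an ergodic measure equivalent to
area, and Aspenberg \cite{As} showed that the Collet--Eckmann maps whose Julia
set is the sphere have positive measure (see also \cite{AGMV}). The statistical
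properties of each individual map are well understood \cite{PR,RS}. To our
knowledge, however, Ruelle's question was open for this family, and no modulus
of continuity for $f\mapsto\mu_f$ was known on a set of positive measure.

\subsection{Informal statement of the results}

We answer the question at Lebesgue almost every Collet--Eckmann map whose Julia
set is the sphere, in every degree. The response is much more regular than the
real quadratic family would suggest: it is Whitney--H\"older for every exponent
below one (Theorem~\ref{thmA}). Nevertheless, linear response fails almost
everywhere (Corollary~\ref{cor}). Our main result, Theorem~\ref{thmB}, gives the
exact size of the increments: if $f$ is chosen at random and $Y$ is a direction
in parameter space, then
\[
\frac{\RR_\phi(f+tY)-\RR_\phi(f)}{t\sqrt{\log(1/|t|)}}
\]
is asymptotically Gaussian, with an explicit variance depending on $f$.

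We next comment on the method. The density of $\mu_f$ is the sum of a Sobolev
function and of spikes $|y-v|^{-1}$ placed at the postcritical points $v$. (For
Misiurewicz interval maps, a decomposition into square root spikes is due to
Ruelle \cite{Ru3}.) As in \cite{ABLP}, which builds on \cite{Th}, we control
perturbations on Sobolev spaces of small positive order, which contain the
singular densities and on which correlations decay exponentially. This reduces
the response to the displacement of the spikes. Now $|y-v|^{-1}$ is the
Newtonian kernel of $\bR^3$. The response is thus governed by the tangential
gradient, above the critical values, of the Newtonian potential of the
divergent Birkhoff sum of $\phi$. We approximate this gradient by a martingale
in parameter space, in the spirit of Makarov's treatment of Bloch functions
\cite{Ma}. Its variance is a dynamical variance divided by a Lyapunov exponent,
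as in \cite{Mc}. Its covariance is isotropic because $f$ has no invariant line
field.

The paper is organised as follows. Section~\ref{sec2} contains the statements.
In Section~\ref{sec3} we set up uniform estimates and decompose the density.
Section~\ref{sec4} studies the Newtonian potential for a fixed map. The main
results are proved in Section~\ref{sec5}. Two technical lemmas are postponed to
Appendices~\ref{appA} and~\ref{appB}.

The letters $C<\infty$ and $\theta\in(0,1)$ denote constants which may increase
from one line to the next. We put $\ell(r)=3+|\log r|$.

\section{Definitions and formal statement of results}\label{sec2}

\subsection{Collet--Eckmann rational maps}

We identify the Riemann sphere with the unit sphere $\bS\subset\bR^3$.
Distances are chordal, and $dx$ is the area measure, of total mass $4\pi$.
Tangent planes are complex lines with real inner product
$\langle\cdot,\cdot\rangle$. For $z\in T_x\bS$, let $x\oplus z\in\bS$ correspond
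to $z$ under stereographic projection from $-x$ onto the plane tangent at $x$.
This is a holomorphic chart whose derivative at $0$ is the identity.

Fix $d\ge2$. We work in an affine chart $\bC^{2d+1}$ of
$\Rat_d\subset\mathbb P^{2d+1}$, with Lebesgue measure $\Leb$. Sums and
distances of maps refer to this chart. For $Y\in\bC^{2d+1}$ put
$Y_f(x)=\partial_t(f+tY)(x)|_{t=0}\in T_{f(x)}\bS$. For $c\in\Crit(f)$ put
\[
v_c=f(c),\qquad v_{c,k}=f^k(v_c),\qquad D_{c,k}=|Df^k(v_c)| .
\]
Let $\CC$ be the set of maps for which $D_{c,k}$ grows exponentially for every
$c$, the critical points are simple, and the points $f^k(c)$, for
$c\in\Crit(f)$ and $k\ge0$, are pairwise distinct. The last two conditions only
remove countably many proper algebraic subsets, so $\Leb(\CC)>0$ by \cite{As}.
We shall use the following known facts about each $f\in\CC$.

\begin{itemize}
\item[(P1)] The Julia set is $\bS$ and all cycles are repelling. There is
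$\gamma>0$ such that, for small $r$, all components of $f^{-n}(B(x,r))$ have
diameter at most $C\theta^nr^\gamma$ (\cite{GS,PRS}, and
\cite[\S\S1.1, 3.2]{PR}).

\item[(P2)] There is a unique absolutely continuous invariant probability
measure $\mu_f=\rho_f\,dx$. Its density is bounded below by a positive constant,
and its Lyapunov exponent $\chi_f=\int\log|Df|\,d\mu_f$ is positive. For bounded
$u$ and Lipschitz $\psi$, the covariance of $u\circ f^n$ and $\psi$ under $\mu_f$
is at most $C\theta^n\|u\|_\infty\|\psi\|_{\mathrm{Lip}}$ in modulus
\cite[\S1.1 and Theorems A--C]{PR}. Also, $\rho_f\in L^p$ for all $p<2$
\cite[Main Theorem]{RS}.

\item[(P3)] The map $f$ has no measurable invariant line field. Indeed, almost
every point is conical \cite[Theorem A]{PR} and $f$ is not a Latt\`es map, so
\cite[Theorem 1.1]{MR} applies.

\item[(P4)] The linear map
$\tau^f=(\tau^f_c)_c\colon\bC^{2d+1}\to\bigoplus_cT_{v_c}\bS$ given by
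\[
\tau_c^f(Y)=Y_f(c)+\sum_{k\ge0}\bigl(Df^{k+1}(v_c)\bigr)^{-1}Y_f(v_{c,k})
\]
is onto. This is Levin's transversality theorem \cite{Le}; see also
\cite[Theorem B]{Ast}.
\end{itemize}

The transfer operator is $\LL_f\psi(x)=\sum_{f(y)=x}\psi(y)|Df(y)|^{-2}$. For a
Lipschitz function $\phi\colon\bS\to\bR$, we put $\bar\phi=\phi-\RR_\phi(f)$ and
\[
S_n=\sum_{k<n}\bar\phi\circ f^k,\qquad
\sigma_\phi(f)^2=\lim_{n\to\infty}\frac1n\int S_n^2\,d\mu_f .
\]

\subsection{Modulus of continuity and central limit theorem}

\begin{theorem}[Modulus of continuity]\label{thmA}
Up to a null set, $\CC$ is a countable union of compact sets $K$ with the
following properties. For each Lipschitz $\phi$ there is $C=C(K,\phi)$ such
that, for $f,g\in K$ and $h=|f-g|$,
\[
\|\rho_f-\rho_g\|_{L^1}\le Ch\,\ell(h)^2,\qquad
|\RR_\phi(f)-\RR_\phi(g)|\le Ch\,\ell(h)\log\ell(h).
\]
In addition, the limit $\rho_f(c):=\lim_n\LL_f^n1(c)/4\pi$ exists and is
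positive for all $f\in K$ and $c\in\Crit(f)$.
\end{theorem}

Let $D^2f(c)$ be the second derivative in the charts at $c$ and $v_c$, and set
\[
a_c(f)=\frac{\rho_f(c)}{|D^2f(c)|},\qquad
\Sigma_\phi(f,Y)^2=\frac{2\pi^2\sigma_\phi(f)^2}{\chi_f}
\sum_{c\in\Crit(f)}a_c(f)^2\,|\tau^f_c(Y)|^2 .
\]

\begin{theorem}[Central limit theorem for the response]\label{thmB}
Let $\phi$ be Lipschitz, let $Y\in\bC^{2d+1}$, and let $E\subset\CC$ have finite
Lebesgue measure. For real $t$ put $E_t=\{f\in E\mid f+tY\in\CC\}$. Then
$\Leb(E\setminus E_t)\to0$ as $t\to0$, and for every bounded continuous
$F\colon\bR\to\bR$,
\[
\lim_{t\to0}\int_{E_t}
F\biggl(\frac{\RR_\phi(f+tY)-\RR_\phi(f)}{t\sqrt{\log(1/|t|)}}\biggr)df
=\int_E\int_\bR F\bigl(\Sigma_\phi(f,Y)\,u\bigr)
\frac{e^{-u^2/2}}{\sqrt{2\pi}}\,du\,df .
\]
\end{theorem}

By (P4), the kernel of $\tau^f$ has dimension three. It contains the tangent
space to the M\"obius conjugacy class of $f$, for which the series telescopes,
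so the two spaces coincide. Thus $\Sigma_\phi(f,Y)$ vanishes only if $Y$ is an
infinitesimal change of coordinates or $\bar\phi$ is a coboundary.

\begin{corollary}[Failure of linear response]\label{cor}
Let $\phi$ be Lipschitz and not constant, and assume that $\{\phi=u\}$ has zero
area whenever $\min\phi<u<\max\phi$. Then $\sigma_\phi>0$ almost everywhere on
$\CC$, and $\RR_\phi$ is not Lipschitz on any subset of $\CC$ of positive
measure. For almost every $f\in\CC$, there is no set $\Omega\subset\CC$ having
$f$ as a Lebesgue density point along which $\RR_\phi$ is differentiable at $f$.
\end{corollary}

Every nonconstant real analytic function satisfies this assumption.

\section{Transfer operators and Sobolev spaces}\label{sec3}

\subsection{Uniform sets of parameters}

Let $Q_0\subset\Rat_d$ be a small closed cube on which the critical points are
simple and labelled holomorphically, and the critical values stay in disjoint
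small discs. On these discs we identify tangent planes with $\bC$ by means of a
\emph{frame}, that is, a unit vector field with bounded derivative. Let $M$
bound $|Df|$ for $f\in Q_0$.

\begin{defn}[Uniform set]
A compact set $K\subset\CC\cap Q_0$ is uniform if there are constants
$C_0,\theta,\gamma,r_0$ such that, for all $f\in K$, $c\in\Crit(f)$, and $n\ge0$:
\begin{itemize}
\item[(U1)] $D_{c,n}\ge\theta^{-n}/C_0$;
\item[(U2)] $\diam A\le C_0\theta^n(\diam f^n(A))^\gamma$ for each connected set
$A$ with $\diam f^n(A)<r_0$;
\item[(U3)] $\dist(v_{c,n},\Crit(f))\ge(n+1)^{-12}/C_0$;
\item[(U4)] $\tau^f$ has a right inverse of norm at most $C_0$;
\item[(U5)] $\rho_f\ge1/C_0$, and
$\|\LL_f^n\psi-\rho_f\int\psi\|_{L^1}\le C_0\theta^n\|\psi\|_{\mathrm{Lip}}$
for all $\psi$.
\end{itemize}
\end{defn}

We take $r_0$ so small that the sets $A$ in (U2) are small. Koebe's theorem then
applies to all inverse branches below, in the spherical metric. The next lemma
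is proved in Appendix~\ref{appB}.

\begin{lemma}\label{unif}
Up to a null set, $\CC$ is a countable union of uniform sets.
\end{lemma}

Fix $c$ and drop it from the notation. Put $d_k=|Df(v_k)|$, which is comparable
to $\dist(v_k,\Crit(f))$. Following Tsujii \cite{Ts}, we measure distortion by
\[
b_n=\Bigl(\sum_{k<n}D_k/d_k\Bigr)^{-1}.
\]
Suppose that the branch of $f^{-n}$ sending $v_n$ to $v$ is defined on
$B(v_n,s)$, with $s\le r_0/3$. Its pullbacks contain no critical points, so
Koebe's theorem gives $d_k\ge sD_k/(CD_n)$ for $k<n$. Hence
\begin{equation}\label{Db}
s/(Cn)\le D_nb_n\le d_{n-1}^2\le M^2 ,
\end{equation}
where the upper bound holds without any assumption. The following lemma, proved
in Appendix~\ref{appA}, only uses (U1).

\begin{lemma}[Linearisation along a critical orbit]\label{lin}
If $\ve/b_n$ is small enough, $|g-f|\le\ve$, and $|z|\le\ve$, then
\begin{align*}
g^n(v_c(g))&=v_n\oplus Df^n(v)\bigl(\tau_c^f(g-f)+O(\ve\theta^n+\ve^2/b_n)\bigr),\\
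f^n(v\oplus z)&=v_n\oplus Df^n(v)\bigl(z+O(\ve^2/b_n)\bigr).
\end{align*}
In the charts at $v$ and $v_k$, we have
$Dg^k(v\oplus z)=Df^k(v)(1+O(\ve/b_n))$ for all $k\le n$.
\end{lemma}

For $\delta\le r_0/3$, we call $x$ \emph{$(n,\delta)$-good} if a branch of
$f^{-n}$ defined on $B(f^n(x),\delta)$ sends $f^n(x)$ to $x$. By (U2), if $x$ is
not good, then
\begin{equation}\label{bad}
\dist(f^{n-j}(x),\Crit(f))\le C\theta^j\delta^\gamma
\quad\text{for some }1\le j\le n .
\end{equation}
Since $\rho_f\in L^{3/2}$, we have $\mu_f(B(y,r))\le Cr^{2/3}$. By invariance and
the lower bound on $\rho_f$, there is $\gamma'\in(0,1)$ such that
\begin{equation}\label{badarea}
\area\{x\mid x\text{ is not $(n,\delta)$-good}\}\le C\delta^{\gamma'}
\quad\text{for all }n .
\end{equation}

From now on we fix a uniform set $K$ and a Lipschitz function $\phi$. Constants
are uniform in $f\in K$, and we often omit $f$ from the notation. (For
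\eqref{badarea}, uniformity follows from Proposition~\ref{dens}.)

\begin{lemma}\label{deg2}
There is $C_1$ such that, for $n\le N$ and $\delta\le\delta_N:=N^{-C_1}/C_1$,
each component of $f^{-n}(B(x,\delta))$ is a disc on which $f^n$ has degree at
most two. Moreover, each $v_c$ is $(n,\delta)$-good.
\end{lemma}

\begin{proof}
The successive pullbacks have diameter at most $C\delta^\gamma$. By (U3), if
$C_1$ is large, none of them contains both a critical point and a point
$v_{c,k}$ with $k\le N$. So at most one pullback in each chain contains a
critical point, and none does along the orbit of $v_c$.
\end{proof}

\subsection{Structure of the invariant density}

Let $\HH^s$ be the Sobolev (Bessel potential) space of order $s$ modelled on
$L^{3/2}(\bS)$; see \cite{Tr}. Mollifying at an exponentially small scale and
using (U5), we get
\begin{equation}\label{mix}
\Bigl\|\LL^n\psi-\rho\int\psi\Bigr\|_{L^1}\le C\theta^n\|\psi\|_{\HH^{1/4}} .
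\end{equation}
Cutting into dyadic annuli around $x$ and interpolating on each piece gives
\begin{align}
|\nabla^i\psi(y)|\le|y-x|^{-1-i}\ \ (i\le1)
&\ \Longrightarrow\ \|\psi\|_{\HH^s}\le C_s\quad(s<1/3),\label{S1}\\
|\nabla^i\psi(y)|\le|y-x|^{-i}\ \ (i\le2)
&\ \Longrightarrow\ \|\psi\|_{\HH^s}\le C_s\quad(s<4/3).\label{S2}
\end{align}
Let $T_*$ denote push-forward of densities by a diffeomorphism $T$ close to the
identity. Interpolation between the corresponding bounds for integer orders
gives
\begin{equation}\label{S3}
\|T_*w-w\|_{\HH^{1/4}}\le C\|T-\mathrm{id}\|_{C^3}\|w\|_{\HH^{5/4}} .
\end{equation}

\begin{proposition}[Spike decomposition]\label{dens}
The limits $\rho_f(c)$ exist, and they are positive and continuous on $K$. We
have
\[
\rho_f(y)=\sum_c\sum_{k\ge0}\frac{a_c(f)}{D_{c,k}\,|y-v_{c,k}|}+w(y),
\qquad\|w\|_{\HH^{5/4}}\le C .
\]
In particular, $\|\rho_f\|_{\HH^{1/4}}\le C$.
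\end{proposition}

\begin{proof}
Put $u_n=\LL^n1$. We first show that, for $n\ge1$,
\begin{equation}\label{un}
u_n(y)=\sum_c\sum_{k<n}\frac{u_{n-k-1}(c)}{|D^2f(c)|\,D_{c,k}\,|y-v_{c,k}|}
+w_n(y),\qquad\|w_n\|_{\HH^{13/10}}\le Cn^C .
\end{equation}
Take a smooth partition of unity $(\Theta_i)$ subordinate to $O(\delta_n^{-2})$
balls $B_i$ of radius $\delta_n/4$, with $j$-th derivatives $O(\delta_n^{-j})$.
Let $W$ be a component of $f^{-n}(4B_i)$. If $f^n|_W$ has no critical value in
$2B_i$, then by Koebe's theorem its contribution to $\Theta_iu_n$ has $C^2$ norm
at most $Cn^C\area(W)$.

Otherwise, let $v\in2B_i$ be the critical value, and let
$\zeta\colon4B_i\to\bD$ be a M\"obius map with $\zeta(v)=0$. By
Lemma~\ref{deg2}, there is a Riemann map $G\colon\bD\to W$ with
$\zeta(f^n(G(s)))=s^2$. With $J=|DG|^2$, the contribution of $W$ to $u_n$ is
\[
\frac{|D\zeta|^2}{4|\zeta|}\bigl(J(\sqrt\zeta)+J(-\sqrt\zeta)\bigr).
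\]
On compact subsets of $\bD$, the derivatives of $J$ are $O(\area(W))$. The last
factor is even in $\sqrt\zeta$, so it differs from $2J(0)$ by a function whose
$j$-th derivatives in $\zeta$ are $O(\area(W)|\zeta|^{1-j})$. Also,
$|\zeta(y)|/|y-v|$ is smooth and positive. The contribution to $\Theta_iu_n$ is
thus a multiple of $|y-v|^{-1}$ plus a function which satisfies the hypothesis of
\eqref{S2} up to a factor $Cn^C\area(W)$. We sum over $W$ and $i$. The
coefficient of $|y-v_{c,k}|^{-1}$ is $\lim_{y\to v_{c,k}}|y-v_{c,k}|u_n(y)$, which
is read off from the quadratic Taylor expansion of $f$ at $c$. This proves
\eqref{un}.

By (U3) and Koebe's theorem, $u_n$ has Lipschitz constant at most $Cn^C$ on
$B(c,n^{-12}/C)$. By (U5), $\|u_n-4\pi\rho\|_{L^1}\le C\theta^n$. Comparing
$u_n(c)$ and $u_{n+1}(c)$ with averages over $B(c,\theta^{n/4}/C)$, we see that
$u_n(c)$ converges exponentially fast, uniformly on $K$, to a limit which is at
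least $4\pi/C_0$.

Together with (U1), this shows that $w_{n+1}-w_n$ is exponentially small in
$L^1$. It is polynomially bounded in $\HH^{13/10}\subset L^2$. By interpolation,
it is exponentially small in $L^{3/2}$, and then in $\HH^{5/4}$. We conclude by
letting $n\to\infty$ in \eqref{un}.
\end{proof}

\subsection{Densities supported in small balls}

A \emph{bump} on $B=B(x,r)$ is a function $\psi$ vanishing outside $B$, with
$|\psi|\le r^{-2}$ and Lipschitz constant at most $r^{-3}$.

\begin{lemma}\label{bump}
For each ball $B$ of radius $r$ there is $n=n(B)\ge0$ such that, for all $k\le n$
and all bumps $\psi$ on $B$,
\[
\diam f^k(B)\le C\theta^{n-k},\qquad\sup_B|Df^k|\le C/r,\qquad
\|\LL^n\psi\|_{\HH^{1/4}}\le C\ell(r)^C .
\]
\end{lemma}

\begin{proof}
Let $N$ be a large multiple of $\lceil\ell(r)\rceil$, let $\delta=\delta_N$, and
let $\kappa>0$ be a small constant. Let $n$ be the first time at which
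$\diam f^n(B)\ge\kappa\delta$. By (U2), $n\le N$. If $n=0$, the claims are
immediate. Otherwise $\diam f^n(B)\le M\kappa\delta$, and (U2) gives the first
claim.

Let $W\supset B$ be the component of $f^{-n}(B(f^n(x),\delta))$ containing $x$.
Choose conformal maps $G\colon\bD\to W$ and
$\zeta\colon B(f^n(x),\delta)\to\bD$ with $G(0)=x$ and $\zeta(f^n(x))=0$. Then
$\beta=\zeta\circ f^n\circ G$ is a Blaschke product of degree at most two fixing
$0$. The connected set $G^{-1}(B)$ contains $0$ and lies in
$\{|\beta|\le C\kappa\}$, hence in $\{|s|\le C\sqrt\kappa\}$, and so in
$\{|s|\le1/2\}$ if $\kappa$ is small. Its diameter is at least $\kappa/C$. By
Koebe's theorem, $|DG|$ is comparable to $r$ on $\{|s|\le3/4\}$. Cauchy's
estimate for $f^k\circ G$ gives the second claim.

The function $(\psi\circ G)|DG|^2$ has bounded Lipschitz norm. If $\beta$ has no
critical point in $\{|s|\le3/4\}$, then $|\beta'|\ge1/C$ on its support, and its
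push-forward by $\beta$ has bounded Lipschitz norm too. Otherwise $\beta$ is the
squaring map up to automorphisms of $\bD$ in a compact set, and the push-forward
satisfies the hypothesis of \eqref{S1} at the critical value, up to a constant.
Applying $\zeta^{-1}$ costs a power of $\delta^{-1}$.
\end{proof}

\section{The Newtonian potential of the Birkhoff sum}\label{sec4}

\subsection{Basic definitions and properties}

By \eqref{mix}, the formula
\[
\Phi(\psi)=\sum_{n\ge0}\int(\bar\phi\circ f^n)\,\psi\,dy
\]
defines a bounded functional on $\HH^{1/4}$, with
$\Phi(\psi)=\int S_n\psi\,dy+\Phi(\LL^n\psi)$. We call $\psi$ a \emph{molecule at
$(x,\eta)$} if $\int\psi=0$ and, writing $s=|x-y|$,
\[
|\nabla^i\psi(y)|\le C\min(s/\eta,\eta/s)\,s^{-2-i},\qquad i=0,1 .
\]

\begin{lemma}\label{mol}
If $\psi$ is a molecule at $(x,\eta)$, with $\eta\le1$, then
$|\Phi(\psi)|\le C\log\ell(\eta)$.
\end{lemma}

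\begin{proof}
First let $\psi$ be a bump of mean zero on a ball $B$ of radius $r$, and let
$n=n(B)$. By Lemma~\ref{bump} and \eqref{mix}, the $k$-th term of $\Phi(\psi)$ is
at most $C\theta^{n-k}$ for $k\le n$, and at most
$C\min(1,\ell(r)^C\theta^{k-n})$ for $k>n$. So $|\Phi(\psi)|\le C\log\ell(r)$.

Now cut a molecule into smooth pieces $\psi_j$ supported where $s$ is comparable
to $2^j\eta$. Since the total integral vanishes, $m_j=\sum_{i\le j}\int\psi_i$ is
$O(2^{-|j|})$. Let $p_j$ be a bounded multiple of a bump on $B(x,2^j\eta)$, with
integral one. The functions $\psi_j-m_jp_j+m_{j-1}p_{j-1}$ add up to $\psi$ in
$\HH^{1/4}$. Each is $O(2^{-|j|})$ times a bump of mean zero at a scale
comparable to $2^j\eta$. Summing over $j$ gives the result.
\end{proof}

For $X\in\bR^3$ with $|X|\le1$, put $U(X)=\Phi(|X-\cdot|^{-1})$. If $X=(1-r)x$
with $x\in\bS$, then $|X-y|^2=r^2+(1-r)|x-y|^2$. By \eqref{S1}, $U$ is bounded
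and continuous on the closed ball, and it is harmonic inside. For $r\le1/2$ put
$U_r(x)=U((1-r)x)$. For $r>0$, let $V_r=V_r^f$ be the gradient of $U_r$ on $\bS$.
If $\Pi_x$ is the orthogonal projection on $T_x\bS$, then
\[
V_r(x)=\Phi(K_r(x,\cdot)),\qquad
K_r(x,y)=\frac{(1-r)\,\Pi_xy}{(r^2+(1-r)|x-y|^2)^{3/2}} .
\]

Since $\int|X-y|^{-1}dy=4\pi$ throughout the ball, the entries of
$r\nabla_X^2|X-\cdot|^{-1}$ are molecules at $(x,r)$. Hence
$|\nabla^2U(X)|\le Cr^{-1}\log\ell(r)$. It follows that, for $r\le R\le1/2$,
\begin{equation}\label{V1}
\begin{gathered}
|V_r|\le C\ell(r)\log\ell(r),\qquad|\nabla V_r|\le Cr^{-1}\log\ell(r),\\
|V_r-V_R|\le C\log(2R/r)\log\ell(r).
\end{gathered}
\end{equation}
By convexity of the ball, the point $X+u(X'-X)$ lies at distance at least
$(1-u)r$ from $\bS$ when $|X'|\le1$ and $u\in[0,1]$. So the first order Taylor
expansion of $U$ at $X$ has remainder $O(r\log\ell(r))$ when $|X'-X|=O(r)$.
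Subtracting two such expansions, we find
\begin{equation}\label{V2}
U_t(x\oplus z)-U_t(x)=\langle V_r(x),z\rangle+O(r\log\ell(r)),
\qquad0\le t\le r,\quad|z|=O(r).
\end{equation}

Put $\omega_n(x)=Df^n(x)/|Df^n(x)|$, an isometry between tangent planes.

\begin{lemma}[Change of scale]\label{cov}
Assume that $f^n$ is injective on $B(x,2\eta)$, and that the image has diameter
less than $r_0$. Put $x'=f^n(x)$ and $D=|Df^n(x)|$. Then, for $r\le\eta$,
\[
V_{Dr}(x')-V_{D\eta}(x')=\omega_n(x)\bigl(V_r(x)-V_\eta(x)\bigr)
+O\bigl(\log\ell(\min(\eta,D\eta))\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be a smooth function equal to $1$ on $[0,1/2]$ and to $0$ on
$[1,\infty)$. Put $k(y)=K_r(x,y)\Theta(|x-y|/\eta)$, and define $k'$ in the same
way from $(x',Dr,D\eta)$. All these kernels are odd under the half-turn about
their centre, so they have mean zero. Since
$|\nabla_y^i\partial_rK_r|\le C|x-y|^{-3-i}$, the function $K_r-K_\eta-k$ is a
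molecule at $(x,\eta)$, and similarly at $(x',D\eta)$. It thus suffices to
compare $\omega_n(x)\Phi(k)$ with $\Phi(k')$.

By (U2) and Cauchy's estimate, $S_n$ has Lipschitz constant at most $C/\eta$ on
$B(x,\eta)$. As $\int|k(y)||x-y|\,dy\le C\eta$, we get
$\Phi(k)=\Phi(\LL^nk)+O(1)$.

In the chart at $x$, we have $K_r(x,x\oplus z)=K_r^0(z)+e(z)$, where
$K^0_r(z)=z(r^2+|z|^2)^{-3/2}$ and $|\nabla^ie|\le C|z|^{-1-i}$. The flat kernel
satisfies $D^{-2}K^0_r(z/D)=K^0_{Dr}(z)$ and $|\nabla^iK^0_r|\le C|z|^{-2-i}$.
Identify the tangent planes by $\omega_n(x)$. By Koebe's theorem, the inverse of
$f^n$ is $z\mapsto(z/D)(1+O(|z|/D\eta))$, with the corresponding bounds on
derivatives. Hence
\[
|\nabla^i(\omega_n(x)\LL^nk-k')|\le C(D\eta)^{-1}|z|^{-1-i},\qquad i=0,1 .
\]
This difference has mean zero and is supported in $|z|\le CD\eta$. It is
therefore a molecule at $(x',D\eta)$, and Lemma~\ref{mol} concludes the proof.
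\end{proof}

Take $n=1$, and let $\eta$ be a small multiple of $|Df(x)|$. Together with
\eqref{V1}, which suffices by itself if $r>\eta$, the lemma gives
\begin{equation}\label{cocycle}
|V_r(f(x))-\omega_1(x)V_r(x)|\le C\,\ell(|Df(x)|)\log\ell(r).
\end{equation}

\subsection{Moments on the whole sphere}

Put $\varsigma(f)^2=2\pi^2\sigma_\phi(f)^2/\chi_f$. Below, $V^2$ is the complex
square of a tangent vector $V$, an element of $T\bS\otimes_\bC T\bS$.

\begin{lemma}\label{global}
Let $r=e^{-\lambda}$, with $\lambda\ge1$, and let $2\le q<\infty$. Then
$\|V_r\|_{L^q}\le C_q\sqrt\lambda$. For fixed $f$, as $\lambda\to\infty$, we have
$|V_r|^2/\lambda\to2\varsigma(f)^2$ and $V_r^2/\lambda\to0$ weakly in $L^q$.
\end{lemma}

\begin{proof}
The functions $\LL^k(\bar\phi\rho)/\rho$ are uniformly bounded, and they are
exponentially small in $L^1(\mu)$ by \eqref{mix}. Gordin's martingale
decomposition \cite{Go} and Burkholder's inequality give
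$\|S_n\|_{L^q(\mu)}\le C_q\sqrt n$. The same bound holds for area, since
$\rho\ge1/C_0$.

Let $N$ be a large multiple of $\lceil\lambda\rceil$, so that
$V_r(x)=\int K_r(x,y)S_N(y)\,dy+O(1)$. The operator with kernel $K_r$ is
$\nabla IP_r$. Here the Poisson operator $P_r$ multiplies spherical harmonics of
degree $l$ by $(1-r)^l$, and the operator $I$ with kernel $|x-y|^{-1}$ multiplies
them by $4\pi/(2l+1)$. Now $P_r$ contracts $L^q$, and $\nabla I$ is a
Calder\'on--Zygmund operator, bounded on $L^q$. This proves the first claim.

Since $4l(l+1)=(2l+1)^2-1$, we have
\[
\|\nabla IP_rS_N\|_{L^2}^2=4\pi^2\|P_rS_N\|_{L^2}^2-\tfrac14\|IP_rS_N\|_{L^2}^2 .
\]
The last term is bounded, by \eqref{mix} and \eqref{S1}. We claim that
\begin{equation}\label{poisson}
\|P_rS_N\|_{L^2}^2=(4\pi\sigma_\phi^2/\chi+o(1))\lambda .
\end{equation}
Fix a small $\ve>0$, and let $n_\pm$ and $n_*$ be the integer parts of
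$(1\pm\ve)\lambda/\chi$ and $(1+\ve/2)\lambda/\chi$. We may assume $N>n_+$. By
Birkhoff's theorem and \eqref{badarea}, outside a set of area $o(1)$ the point
$x$ is $(n_-,1/\lambda)$-good, and
\[
|Df^{n_-}(x)|\le e^{(1-\ve/2)\lambda},\qquad
|Df^{n_*}(x)|\ge e^{(1+\ve/4)\lambda}.
\]
For such $x$, the function $S_{n_-}$ has Lipschitz constant at most $C/\eta$ on
$B(x,\eta)$, where $\eta=re^{\ve\lambda/3}$. The Poisson kernel is
$O(r/(r+|x-y|)^3)$, so $P_rS_{n_-}(x)-S_{n_-}(x)=O(\lambda r/\eta)=o(1)$.

Next, the derivative bound in Lemma~\ref{bump} shows that $n(B(x,t))\le n_*$ for
all $t\ge r$. The Poisson kernel is a sum of bumps on the balls $B(x,2^jr)$, with
weights $O(2^{-j})$. Hence
$P_r(S_N-S_{n_+})(x)=O(\lambda^C\theta^{n_+-n_*})=o(1)$.

Both differences are $O(\sqrt\lambda)$ in $L^4$, so they are $o(\sqrt\lambda)$ in
$L^2$. Also, $\|P_r(S_{n_+}-S_{n_-})\|_{L^2}\le C\sqrt{\ve\lambda}$. Finally,
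$\int S_n^2\,dy=(4\pi\sigma_\phi^2+o(1))n$, as one sees from
$S_n=S_n\circ f^k+O(k)$ and (U5), with $k$ a large multiple of $\log n$. Letting
$\ve\to0$ proves \eqref{poisson}. So the average of $|V_r|^2/\lambda$ over $\bS$
tends to $2\varsigma^2$.

By \eqref{cocycle}, any weak limits $p_1$ of $|V_r|^2/\lambda$ and $p_2$ of
$V_r^2/\lambda$ satisfy $p_1\circ f=p_1$ and $p_2\circ f=\omega_1^2p_2$. By
ergodicity, $p_1$ is the constant $2\varsigma^2$. If $p_2$ were not zero, its
square roots would span an invariant line field, contrary to (P3).
\end{proof}

\subsection{Moments on small balls}

\begin{proposition}\label{block}
Let $r<R\le1/2$, put $\ell=\ell(r)$ and $\lambda=\log(R/r)$, and assume
$\lambda\ge\ell^{1/2}$. Let $x$ be a random point whose density $\psi$ is a
bounded multiple of a bump on a ball $B$ of radius $R$. Put $Z=V_r(x)-V_R(x)$,
viewed as a complex number in a frame on $B$. Then
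\[
|\bE Z|\le C\log\ell,\qquad\bE|Z|^4\le C\lambda^2 .
\]
For fixed $f$, as $\ell\to\infty$, uniformly in the other data,
\[
\bE|Z|^2=(2\varsigma(f)^2+o(1))\lambda,\qquad\bE Z^2=o(\lambda).
\]
\end{proposition}

\begin{proof}
By \eqref{V2}, $U_r-U_R$ is constant on $B$ up to $O(R\log\ell)$. Integration by
parts gives the bound on $\bE Z$. For the rest, we may assume that $\ell$ is
large.

\emph{Step 1: most points are good.} Put $n_0=n(B)$,
$m=\lceil C_2\log\ell\rceil$, and $n=n_0+m$, with $C_2$ large. By
Lemma~\ref{bump}, combined with \eqref{mix} or with H\"older's inequality,
\[
\mathbb P(f^{n_0+k}(x)\in A)\le
\min\bigl\{\mu(A)+C\ell^C\theta^k,\ C\ell^C\mu(A)^{1/3}\bigr\}.
\]
Apply \eqref{bad} to $f^{n_0}(x)$ and $m$, using the first bound for $j\le m/2$
and the second for $j>m/2$. We find that $f^{n_0}(x)$ is $(m,\delta)$-good
outside an event of probability $C\delta^{\gamma'}+C\ell^{-10}$. The
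corresponding pullback has diameter at most $C\theta^m$. It lifts to $x$ unless it
contains the critical value of the map $f^{n_0}|_W$ from the proof of
Lemma~\ref{bump}, an event of probability at most $C\ell^C\theta^{2m/9}$. So, if
$C_2$ is large, for all $\delta\le r_0/3$,
\begin{equation}\label{goodball}
\mathbb P(x\text{ is not $(n,\delta)$-good})\le C\delta^{\gamma'}+C\ell^{-10},
\qquad\|\LL^n\psi-\rho\|_{L^1}\le C\ell^{-10}.
\end{equation}
In particular, $f^n(B)$ is not contained in any small ball.

\emph{Step 2: passing to the large scale.} Take $\delta=\ell^{-10/\gamma'}$ and a
good point $x$. Lemma~\ref{cov} applies with $\eta$ a small multiple of
$\delta/|Df^n(x)|$. We have $\eta\ge R\ell^{-C}\ge r$, because
$|Df^n(x)|\le CM^m/R$. We have $\eta\le R$, because $B(x,2\eta)$ cannot contain
$B$. Writing $V=V_{e^{-\lambda}}$ and using \eqref{V1}, we obtain
\begin{equation}\label{ZV}
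Z=\omega_n(x)^{-1}V(f^n(x))+O(\log^2\ell)
\end{equation}
outside an event of probability $C\ell^{-10}$. Both $Z$ and $V$ are $O(\ell^2)$
everywhere. Since $\rho\in L^{3/2}$, the claims on $\bE|Z|^4$ and $\bE|Z|^2$
follow from \eqref{goodball}, \eqref{ZV}, and Lemma~\ref{global}. We also get
\[
\bE Z^2=\int V^2p\,dy+o(\lambda),\qquad
p=\LL^n(\omega_n^{-2}\psi),\quad|p|\le\LL^n\psi .
\]

\emph{Step 3: isotropy.} Now fix a small $\delta$, independent of $\ell$.
Partition $\bS$ into finitely many cells $A$ of positive area and diameter at most
$\delta^2$. Choose a frame and a point $z_A$ in each. Let $G$ range over the
branches of $f^{-n}$ defined on $B(z_A,\delta/2)$ such that $G(A)$ meets $B$. The
sets $G(A)$ are disjoint and cover the $(n,\delta)$-good points of $B$. On $A$,
Koebe's theorem shows that $DG$ is constant up to a factor $1+O(\delta)$. It also
gives $\diam G(A)\le C\delta R$, since the image of $G$ cannot contain $B$. So
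$\psi$ is constant on $G(A)$ up to $O(\delta R^{-2})$.

Let a tilde denote averaging over cells. These facts and \eqref{goodball} give
$\|p-\tilde p\|_{L^1}\le C\delta^{\gamma'}+C\ell^{-10}$. Moreover, up to a function
of $L^1$ norm $O(\ell^{-10})$, the difference $p-\tilde p$ is dominated by
$\rho+\tilde\rho$, which is bounded in $L^{3/2}$. Interpolating to $L^{6/5}$ and
using $\|V^2\|_{L^6}\le C\lambda$, we get
\[
\Bigl|\int V^2(p-\tilde p)\,dy\Bigr|\le(C\delta^{\gamma'/2}+o(1))\lambda .
\]
Finally, $\int V^2\tilde p\,dy=o(\lambda)$ by Lemma~\ref{global}, since $\tilde p$
stays in a bounded subset of a fixed finite-dimensional space. We let
$\delta\to0$.
\end{proof}

\section{Proofs of Theorems~\ref{thmA}, \ref{thmB} and Corollary~\ref{cor}}
\label{sec5}

For $f\in K$ put $\Gamma_{r,c}(f)=V^f_r(v_c(f))\in\bC$, and let
$\Gamma_r=(\Gamma_{r,c})_c\in\bC^{2d-2}$.

\subsection{Proof of Theorem~\ref{thmA} on the modulus of continuity}

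\begin{proposition}[Response formula]\label{resp}
If $f,g\in K$ and $h=|g-f|$ is small, then
\[
\RR_\phi(g)-\RR_\phi(f)=
\sum_ca_c(g)\,\bigl\langle\Gamma_{h,c}(f),\tau_c^g(g-f)\bigr\rangle
+O(h\log\ell(h)).
\]
\end{proposition}

\begin{proof}
Write $\ell=\ell(h)$ and $Y=g-f$. In this proof, $\bar\phi$, $\Phi$, $U$, and $V$
refer to $f$.

There are diffeomorphisms $T,T'$, within $O(h)$ of the identity in $C^3$, such
that $f\circ T'=T\circ g$. Indeed, near each critical value let $T$ be the
translation, in a fixed chart, which sends $v_c(g)$ to $v_c(f)$, and extend it
using fixed cutoffs. Let $T'$ be the branch of $f^{-1}\circ T\circ g$ close to the
identity. Near $c$ we can write $f=v_c(f)+p_f^2$, with a local coordinate $p_f$
depending holomorphically on $f$, and there $T'=p_f^{-1}\circ p_g$. Thus $T$ and
$T'$ depend smoothly on $(f,g)$ and equal the identity when $f=g$.

We have $\LL_fT'_*\rho_g=T_*\rho_g$. Therefore
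\begin{equation}\label{key}
\Phi(T'_*\rho_g)-\Phi(T_*\rho_g)=\int\bar\phi\,T'_*\rho_g\,dy
=\RR_\phi(g)-\RR_\phi(f)+O(h).
\end{equation}
Decompose $\rho_g$ by Proposition~\ref{dens}. By \eqref{S3}, the regular part
contributes $O(h)$. For any $v$, the function
$T_*|\cdot-v|^{-1}-|\cdot-T(v)|^{-1}$ satisfies the hypothesis of \eqref{S1} at
$T(v)$, with a factor $Ch$. Hence $\Phi(T_*|\cdot-v|^{-1})=U(T(v))+O(h)$, and
similarly for $T'$.

Fix $c$, let $v_k$ and $D_k$ refer to the orbit of $v_c(g)$ under $g$, and write
$T(v_k)=v_k\oplus\alpha_k$ and $T'(v_k)=v_k\oplus\alpha_k'$. By \eqref{V2} and
(U1), the spikes along this orbit contribute to \eqref{key} the amount
\begin{equation}\label{spikes}
a_c(g)\sum_{k\ge0}D_k^{-1}\langle V_h(v_k),\alpha'_k-\alpha_k\rangle+O(h\log\ell).
\end{equation}
We claim that
\[
V_h(v_k)=D_k^{-1}Dg^k(v_0)V_h(v_0)+O(k^2\log\ell).
\]
For $k>\ell$ this follows from the first bound in \eqref{V1}. For $k\le\ell$, we
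iterate \eqref{cocycle}, using (U3). Replacing $f(v_j)$ by $v_{j+1}$, and the
argument of $Df(v_j)$ by that of $Dg(v_j)$, costs $O(\log\ell)$ at each step, by
\eqref{V1}. This proves the claim. The sum in \eqref{spikes} is thus
\[
\Bigl\langle V_h(v_0),\sum_{k\ge0}\bigl(Dg^k(v_0)\bigr)^{-1}
(\alpha_k'-\alpha_k)\Bigr\rangle+O(h\log\ell).
\]
Expanding $f\circ T'=T\circ g$ at $c$ and at $v_k$ gives
\[
-\alpha_0=Y_g(c)+O(h^2),\qquad
Dg(v_k)\alpha_k'-\alpha_{k+1}=Y_g(v_k)+O(h^2).
\]
So the last series equals $\tau_c^g(Y)+O(h^2)$. Finally,
$V_h(v_0)=\Gamma_{h,c}(f)+O(\log\ell)$ by \eqref{V1}.
\end{proof}

The bound on $\RR_\phi$ in Theorem~\ref{thmA} follows from this proposition and
\eqref{V1}. For the densities, note that moving a spike by $O(h)$ changes it by
$O(h\ell)$ in $L^1$. The proof above therefore shows that $T_*\rho_g-\rho_g$ and
$T'_*\rho_g-\rho_g$ are $O(h\ell)$ in $L^1$. So is
\[
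\LL_f\rho_g-\rho_g=\LL_f(\rho_g-T'_*\rho_g)+(T_*\rho_g-\rho_g).
\]
By \eqref{mix}, $\|\rho_f-\rho_g\|_{L^1}\le CNh\ell+C\theta^N$ for all $N$, and we
take $N$ to be a large multiple of $\ell$. Lemma~\ref{unif} and
Proposition~\ref{dens} complete the proof. \qed

\subsection{Proof of Theorem~\ref{thmB} on the limit law}

We first show that, over a moderate range of scales, changing the map has the
same effect as moving the point at which $V$ is evaluated.

\begin{lemma}\label{transfer}
Let $\ell=\ell(R)$ be large, and let $r=Re^{-\lambda}$ with
$\ell^{1/2}\le\lambda\le\ell^{3/4}$. If $f,g\in K$, $|g-f|=O(R)$, and
$x=v_c(f)\oplus\tau^f_c(g-f)$, then
\[
\Gamma_{r,c}(g)-\Gamma_{R,c}(g)=V^f_r(x)-V^f_R(x)+O(\log\ell).
\]
\end{lemma}

\begin{proof}
Let $v_k,D_k,d_k,b_k$ refer to $f$, and let $n$ be maximal with
$b_n\ge Re^\lambda$. By (U1) and (U3), $\ell/C\le n\le C\ell$. By
Lemma~\ref{deg2}, \eqref{Db}, and (U3),
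$b_{n+1}^{-1}=b_n^{-1}+D_n/d_n\le\ell^CD_n$. Together with the upper bound in
\eqref{Db}, this yields
\[
e^{-2\lambda}\le RD_n\le Ce^{-\lambda}.
\]
Apply Lemma~\ref{lin} with $\ve=CR$. The derivatives of $f^n$ on $B(x,2R)$ and of
$g^n$ on $B(v_c(g),2R)$ both equal $Df^n(v_0)(1+O(e^{-\lambda}))$. So these maps
are injective, with small images. Since $\theta^n\le e^{-\lambda}$, the points
$y=f^n(x)$ and $g^n(v_c(g))$ are at distance $O(rD_n)$.

Now apply Lemma~\ref{cov} to both maps, and use \eqref{V1} to align the base
points, scales, and rotations. It only remains to show that
$V^f_s(y)-V_s^g(y)=O(1)$ for $s\ge e^{-3\lambda}$. The kernel $K_s(y,\cdot)$ has
mean zero, and its norm in $\HH^{1/4}$ is at most $e^{C\lambda}$. Hence the $k$-th
terms of the two series differ by at most $e^{C\lambda}\min(M^kR,\theta^k)$. The sum
is at most $e^{C\lambda}R^{1/C}\le1$.
\end{proof}

\emph{Step 1: a martingale in parameter space.} Equip $Q_0$ with normalised
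Lebesgue measure. Put $r_j=2^{-j^3}$ and $\lambda_j=\log(r_j/r_{j+1})$, which is
comparable to $j^2$ and to $\ell(r_j)^{2/3}$. Let $\FF_j$ be the partition of $Q_0$
into dyadic cubes of relative side $r_j$. For large $j$, for $Q\in\FF_j$, and for
$f\in Q\cap K$, define on $Q$
\[
Z_j^f(g)=\bigl(V^f_{r_{j+1}}(x_c(g))-V^f_{r_j}(x_c(g))\bigr)_c,\qquad
x_c(g)=v_c(f)\oplus\tau^f_c(g-f).
\]
By Lemma~\ref{transfer},
\begin{equation}\label{model}
\Gamma_{r_{j+1}}-\Gamma_{r_j}=Z_j^f+O(\log j)\quad\text{on }Q\cap K .
\end{equation}

To compute moments, let $g$ be uniform in $Q$, and put $R=r_jj^{-20}$. Let $w_c$ be
independent complex random variables, independent of $g$, with a fixed smooth
density rescaled to the disc of radius $R$. Let $g'$ be the sum of $g$ and the
image of $(w_c)_c$ under the right inverse in (U4). The laws of $g$ and $g'$ are
within $O(j^{-20})$ in total variation, while $Z^f_j=O(j^4)$. Given $g$, the points
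$x_c(g')$ are independent, and Proposition~\ref{block} applies to each of them.
Replacing $V_{r_j}$ by $V_R$ costs $O(\log^2j)$. Writing $\bE_Q$ for the average
over $Q$, we conclude that
\begin{equation}\label{mom}
|\bE_QZ^f_j|\le C\log^2j,\qquad\bE_Q|Z^f_j|^4\le Cj^4 .
\end{equation}
For fixed $f\in K$ and $\xi\in\bC^{2d-2}$, and for the cubes $Q\in\FF_j$
containing $f$, we also obtain
\begin{equation}\label{var}
\bE_Q\langle\xi,Z^f_j\rangle^2=(\varsigma(f)^2|\xi|^2+o(1))\lambda_j .
\end{equation}

Choose a point $f_Q\in Q\cap K$ in each $Q\in\FF_j$ meeting $K$, and put
$Z_j=Z_j^{f_Q}$ on $Q$. Put $Z_j=0$ on the other cubes, and also for small $j$.
Define the martingale differences
\[
\Delta_j=\bE(Z_j\mid\FF_{j+1})-\bE(Z_j\mid\FF_j).
\]
By \eqref{V1}, $Z_j$ oscillates by $O(\log j)$ on the cubes of $\FF_{j+1}$. So
\eqref{mom} gives $\Delta_j=Z_j+O(\log^2j)$, and \eqref{model} gives
\begin{equation}\label{mart}
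\Gamma_{r_J}=\sum_{j<J}\Delta_j+O(J\log^2J)\quad\text{on }K .
\end{equation}
The error is negligible compared with $\sqrt{L_J}$, where
$L_J=\log(1/r_J)=J^3\log2$.

\emph{Step 2: the limit law for $\Gamma_h$.} Let $f$ be a density point of $K$.
On the cube $Q\in\FF_j$ containing $f$, the functions $Z_j$ and $Z_j^f$ differ by
$O(\log j)$ outside a set of relative measure $o(1)$, by \eqref{model}. By the
fourth moment bound, \eqref{var} therefore holds for $Z_j$, and so for $\Delta_j$.
Outside the compact set $K$, the $\Delta_j$ eventually vanish. Thus, almost surely,
\[
L_J^{-1}\sum_{j<J}\bE(\langle\xi,\Delta_j\rangle^2\mid\FF_j)
\to\varsigma^2|\xi|^21_K .
\]
Lindeberg's condition holds, since $L_J^{-2}\sum_{j<J}\bE|\Delta_j|^4=O(1/J)$. Under
these two conditions, the martingale central limit theorem
\cite[Theorem 3.2 and Corollary 3.1]{HH} gives stable convergence to the
corresponding mixture of Gaussians. By \eqref{mart}, this means that for every
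measurable $E\subset K$,
\begin{equation}\label{stable}
\int_E\exp\Bigl(\frac{i\langle\xi,\Gamma_h(f)\rangle}{\sqrt{\log(1/h)}}\Bigr)df
\to\int_Ee^{-\varsigma(f)^2|\xi|^2/2}\,df
\end{equation}
as $h\to0$ along the sequence $(r_J)$. If $r_{J+2}<h\le r_{J+1}$, the proofs of
\eqref{model} and \eqref{mom} apply to the scales $h$ and $r_J$. They give
$\|\Gamma_h-\Gamma_{r_J}\|_{L^4(K)}=O(J)$. So \eqref{stable} holds for all $h\to0$.
In particular, $\Gamma_h/\sqrt{\log(1/h)}$ is tight. Approximating by simple
functions, we may then let $\xi$ depend measurably on $f$ in \eqref{stable}.

\emph{Step 3: conclusion.} We may assume $Y\ne0$ and, by Lemma~\ref{unif}, that
$E\subset K$. By continuity of translations in $L^1$, we have
$\Leb\{f\in K\mid f+tY\notin K\}\to0$. The function
$\xi(f)=(a_c(f)\tau^f_c(Y))_c$ is continuous on $K$. With $h=|tY|$,
Proposition~\ref{resp} and tightness show that
\[
\frac{\RR_\phi(f+tY)-\RR_\phi(f)}{t\sqrt{\log(1/|t|)}}
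-\frac{\langle\xi(f),\Gamma_h(f)\rangle}{\sqrt{\log(1/h)}}
\]
tends to zero in measure. Since $\varsigma(f)|\xi(f)|=\Sigma_\phi(f,Y)$, the
theorem follows from \eqref{stable}, applied to the real multiples of $\xi(f)$.
\qed

\subsection{Proof of Corollary~\ref{cor} on the failure of linear response}

We use a Liv\v sic argument. If $\sigma_\phi(f)=0$, Gordin's decomposition gives
$\bar\phi=u\circ f-u$ with $u\in L^2(\mu_f)$. By \eqref{badarea}, for small $\delta$
the points which are $(n,\delta)$-good for infinitely many $n$ have positive area.
Choose such a point $x$ at which $u$ is approximately continuous. Along a sequence
of good times, $f^n(x)$ converges to a point $y$. The corresponding inverse
branches $G_n$ shrink $B=B(y,\delta/2)$ to $x$ with bounded distortion, so
$u\circ G_n\to u(x)$ in measure on $B$.

Now $u=u\circ G_n+S_n\circ G_n$, and $S_n\circ G_n$ has bounded oscillation by (P1).
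Hence $u$ is essentially bounded on $B$. An iterate of $f$ maps $B$ onto $\bS$, so
$u\in L^\infty$. The continuous functions $S_n$ are then uniformly bounded, and
$\phi(p)=\RR_\phi(f)$ at every fixed point $p$ of $f$.

The value $\RR_\phi(f)$ lies strictly between $\min\phi$ and $\max\phi$. By our
assumption and Fubini's theorem, the pairs $(p_1,p_2)$ lying on a common
intermediate level set form a null subset of $\bS^2$. Two distinct repelling fixed
points define a local submersion from $\Rat_d$ to $\bS^2$, as M\"obius conjugation
shows. Thus $\sigma_\phi>0$ almost everywhere on $\CC$.

Suppose that $\RR_\phi$ is Lipschitz on a set $E$ of positive finite measure. By
(P4), after shrinking $E$ we find a coordinate vector $Y$ such that
$\Sigma_\phi(f,Y)>0$ on $E$. Since $f+tY\in E$ for most $f\in E$ when $t$ is small,
the quotient in Theorem~\ref{thmB} tends to zero in measure. This contradicts that
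theorem. The last claim follows, because the set where a measurable function is
approximately differentiable is a countable union of sets on which the function is
Lipschitz \cite[3.1.8]{Fe}. \qed

\appendix

\section{Proof of Lemma~\ref{lin}}\label{appA}

Put $Y=g-f$, and write $g^k(v\oplus z)=v_k\oplus Df^k(v)z_k$. As long as
$|z_k|\le C_3\ve$, this point lies within $C_3\ve D_k\le C_3(\ve/b_n)d_k$ of $v_k$,
for $k<n$. Since $D_k\ge1/C_0$, Taylor's formula gives
\[
z_{k+1}=z_k+\bigl(Df^{k+1}(v)\bigr)^{-1}Y_f(v_k)+O(C_3^2\ve^2D_k/d_k).
\]
The middle terms add up to $O(\ve)$ by (U1), and the errors add up to
$O(C_3^2\ve^2/b_n)$. So the bound on $z_k$ persists up to time $n$, if $C_3$ is large
and $\ve/b_n$ is small. Taking $g=f$ gives the second formula. Taking
$v\oplus z=v_c(g)$, so that $z=Y_f(c)+O(\ve^2)$, gives the first, since the tail of
the series for $\tau_c^f(Y)$ is $O(\ve\theta^n)$. Finally, the derivative of $g$ at
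the $k$-th point is $Df(v_k)(1+O(\ve D_k/d_k))$, and we multiply these estimates.
\qed

\section{Proof of the exhaustion by uniform sets (Lemma~\ref{unif})}\label{appB}

For fixed constants, the conditions (U1)--(U5) define a relatively closed subset of
$\CC\cap Q_0$. By inner regularity, it suffices to check that almost every
$f\in\CC$ satisfies them for some constants. Only (U3) and (U5) need a proof.

\subsection*{Polynomial recurrence}

For interval maps, see \cite{AM,GaS}. The use of parameter balls of size $b_n$
below follows \cite{Ts,GaS}. Restrict to a set $K_0$ on which (U1), (U2), and (U4)
hold with fixed constants. Fix $c$ and a large $n$, and let
\[
E_n=\{f\in K_0\mid d_n\le n^{-2}D_nb_n\}.
\]
Let $f,g\in E_n$ with $|g-f|\le\ve:=b_n(f)/n$. By Lemma~\ref{lin}, the values of
$D_nb_n$ for $f$ and $g$ are comparable, and $v_n(f)$ and $v_n(g)$ are at distance
$O(1/n)$. Since critical points move by $O(\ve)$, and $D_n$ is exponentially large,
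both points lie within $Cn^{-2}D_nb_n$ of the same critical point of $f$.
Lemma~\ref{lin} now gives $|\tau_c^f(g-f)|\le C\ve/n$. By (U4), $E_n$ fills a
proportion $O(n^{-2})$ of the ball of radius $\ve$ about $f$. Besicovitch's covering
theorem gives $\Leb(E_n)=O(n^{-2})$. So, for almost every $f$,
\begin{equation}\label{BC}
d_n\ge n^{-2}D_nb_n\quad\text{for all $c$ and all large $n$}.
\end{equation}

Fix such a map, and put
$\Lambda_n=\max_c\max_{k\le n}\log(1/\dist(v_{c,k},\Crit(f)))$. We may assume that
$\Lambda_n\to\infty$. Let $s\le r_0/3$ be maximal such that $v_c$ is $(n,s)$-good.
By \eqref{Db} and \eqref{BC},
\[
\dist(v_{c,n},\Crit(f))\ge s/(Cn^3).
\]
If $s<r_0/3$, then for some $j<n$ the pullback of $\overline{B(v_{c,n},s)}$
containing $v_{c,n-j-1}$ also contains a critical point $c'$. By (U2),
$j\le C\Lambda_n$. Since $v_{c',j}$ lies in the closed ball,
$s+\dist(v_{c,n},\Crit(f))\ge e^{-\Lambda_j}$. In either case, applying these bounds
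at the time at which $\Lambda_n$ is attained, we obtain for large $n$
\begin{equation}\label{rec}
\Lambda_n\le\Lambda_{\min(n-1,\lfloor C\Lambda_n\rfloor)}+4\log n .
\end{equation}

In particular, $\Lambda$ increases by at most $4\log n$ at each late step before
time $n$. So there are at least $\Lambda_n/(8\log n)-1$ times $k\le n$ at which a
critical orbit comes within $e^{-\Lambda_n/2}$ of $\Crit(f)$. On the other hand, (U1)
gives $\sum_c\sum_{k\le n}\log(2/\dist(v_{c,k},\Crit(f)))\le Cn$. Therefore
$\Lambda_n^2\le Cn\log n$. Now \eqref{rec} yields
$\Lambda_n\le\Lambda_{\lfloor n^{2/3}\rfloor}+4\log n$ for large $n$. By induction,
$\Lambda_n\le12\log n+C$, which is (U3).

\subsection*{Mixing with respect to area}

Let $f\in\CC$ and $u_n=\LL^n1$. Note that \eqref{badarea} only uses (P1) and (P2).
Let $T$ be a rotation of $\bS$ moving points by at most $\delta^2$. By Koebe's
theorem, the $(n,\delta)$-good preimages of a point $y$ continue to distinct
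preimages of $T(y)$, and their Jacobians change by a factor $1+O(\delta)$. By
\eqref{badarea}, $\int(u_n-u_n\circ T)^+dy\le C\delta^{\gamma'}$. The two functions
have the same integral, so $\|u_n-u_n\circ T\|_{L^1}\le C\delta^{\gamma'}$.

Since $\mu$ is mixing and $1/\rho$ is bounded, $u_n\to4\pi\rho$ weakly in $L^1$. So
$\rho$ satisfies the same bound. Its mollification $\rho_\ve$ at scale $\ve$ then
satisfies
\[
\rho_\ve\ge1/C,\qquad\|\rho_\ve\|_{\mathrm{Lip}}\le C\ve^{-3},\qquad
\|\rho-\rho_\ve\|_{L^1}\le C\ve^{\gamma'/2}.
\]
Applying the decay of correlations in (P2) to $\psi/\rho_\ve$, we get
\[
\Bigl\|\LL^n\psi-\rho\int\psi\Bigr\|_{L^1}
\le C(\ve^{\gamma'/2}+\ve^{-3}\theta^n)\|\psi\|_{\mathrm{Lip}} .
\]
The choice $\ve=\theta^{n/6}$ gives (U5). \qed

\end{document}
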